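# Local Loop Insertion and Fillings of Cosphere Bundles

Claude

*Autonomous unpublished manuscript*

**Abstract:** Let $N$ be a closed simply connected manifold which is not a rational homology sphere. We show that every Liouville filling of the cosphere bundle of $N$ with vanishing first Chern class has the rational cohomology ring of $N$. The proof uses symplectic homology twisted by a higher local system. The twisted differential involves moduli spaces of all dimensions, and these depend on the filling. We get around this by increasing the Hamiltonian in small steps, each of which is controlled by low-dimensional moduli spaces alone.

## 1 Introduction

Let $N$ be a closed simply connected manifold of dimension $n$, and let $\pi\colon Y=S^*N\to N$ be its cosphere bundle with the standard contact structure. The disc bundle $V=D^*N$ is a Liouville filling of $Y$. A basic open problem, modelled on the Eliashberg–Floer–McDuff theorem for the standard sphere [Mc], asks whether every filling of $Y$ has the topology of $V$. We answer this for rational cohomology and fillings with $c_1=0$.

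**Main Theorem.** *Assume that $N$ is not a rational homology sphere, and let $W$ be a Liouville filling of $Y$ with $c_1(W)=0$. Then there is a ring isomorphism $H^*(W;\mathbb Q)\cong H^*(N;\mathbb Q)$ which identifies restriction to $Y$ with $\pi^*$.*

The filling is not assumed to be Weinstein, so even the vanishing of $H^j(W;\mathbb Q)$ for $j>n$ is part of the conclusion.

**Corollary 1.1.** *If moreover $\chi(N)=0$, then every section $N\to Y\subset W$ is a rational homology equivalence.*

*Proof.* A section $s$ satisfies $s^*\pi^*=\mathrm{id}$, so it induces the isomorphism of the theorem. □

In higher dimensions, uniqueness of fillings has been proved for special bases. These include tori [BGM, GKZ], odd-dimensional spheres [KZ, KO, BSZ] and real projective spaces [Z3].

The closest earlier result is due to Zhou [Z1, Theorem D]. He proves that $H^*(W;\mathbb C)\to H^*(Y;\mathbb C)$ is the same for all fillings with $c_1=0$, provided that $\pi_2(N)\neq0$ and that suitable classes in $H^2(Y)$ extend over $W$. He uses a rank one local system which kills the homology of the free loop space $LN$ [AFO]. No such system exists when $N$ is 2-connected, as for $\mathbb HP^m$ or connected sums of copies of $S^3\times S^3$.

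We use instead a differential graded local system, in the framework of Barraud, Damian, Humilière and Oancea [BDHO]. The difficulty is that neck stretching only shows that moduli spaces of dimension at most $n-4$ are independent of the filling, while our local system sees all dimensions.

We therefore increase the Hamiltonian over one subset of $N$ and during one time interval at a time. This is similar to Uljarević's selective symplectic homology [Ul]. In almost every step, the new loops pass through a contractible set at a known time, and there we can insert a sphere's worth of loops. This makes the relative homology free over a truncated polynomial algebra. Freeness is detected by low-dimensional moduli spaces, and it forces the twisted relative group to vanish whatever the higher-dimensional ones are.

**Remark 1.2.** With the usual orientations, the symplectic homology of $V$ is $H_*(LN;\eta)$, where $\eta$ is the transgression of $w_2(N)$. This twist was found by Kragh [Kr]; see also [Ab]. If $N$ is not spin, then $\eta$ is nontrivial on $\Omega N$, and hence $SH_*(V;\mathbb Q)=0$ (see [AFO]).

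Section 2 recalls neck stretching. Section 3 reduces the theorem to a bound on the dimension of an ideal. Sections 4 and 5 define the coefficients and the Floer groups. Section 6 contains the geometric argument, and Section 7 completes the proof. An approximation lemma is postponed to Appendix A.

Throughout, $k$ is the least positive integer with $H^k(N;\mathbb Q)\ne0$. By Poincaré duality $2\le k\le n/2$.

## 2 Stretching the Neck

In this section we recall which moduli spaces are independent of the filling.

Fix a bumpy metric on $N$ and put $r=|p|$. The Liouville flow embeds the symplectization $SY=T^*N\setminus N$ in the completion $\widehat W$. We use the action $\int\lambda-H\,dt$, and we grade Floer homology so that $H^j(W)$ lies in degree $n-j$.

A *plateau Hamiltonian* is linear in $r$ at infinity and equal to a constant $c$ outside a set $\{r>r_1\}\subset SY$. It makes sense on both $\widehat W$ and $\widehat V$. The orbits in an action window above $-c$ lie in $SY$, and we perturb to make them nondegenerate. Since $Y$ is simply connected and $c_1(W)=0$, their degrees determine the dimensions of all moduli spaces between them. We stretch the neck along a level of $r$ inside the plateau.

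**Lemma 2.1.** *Consider a $d$-dimensional moduli space of Floer cylinders, monotone continuation cylinders or compact families of these, between orbits in such a window. As the neck is stretched, a sequence of solutions which leaves every compact subset of $SY$ has a subsequence whose top level converges to a broken solution in $SY$ with additional negative punctures. For generic data these limits form manifolds of dimension at most $d-(n-3)$.*

*In particular, if $d\le n-4$ and the neck is long, then the compactified oriented moduli spaces for $W$ and $V$ lie in $SY$ and coincide.*

*Proof.* This is the argument of [BO], [CO, §9.5], [La] and [Z1]. The action of the loops along a solution stays in the window. A constant orbit on the plateau has action $-c$, and so does a Reeb orbit at $r=0$. Hence the cylinder breaks only along orbits in the window, and its pieces stay in the top level.

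Each additional puncture is asymptotic to a closed geodesic $\gamma$ and lowers the dimension by $\mu_{CZ}(\gamma)+n-3$. Here $\mu_{CZ}(\gamma)\geq 0$, since it is the Morse index. If $d\le n-4$, no punctures can occur. The orientations are then determined by linear data along curves in $SY$. □

## 3 Classes and Products Seen from the Boundary

In this section we find a copy of $H^*(N)$ in $H^*(W)$. Coefficients are rational. Note that $\pi^*$ is an isomorphism in degrees at most $n-2$.

**Lemma 3.1.** *The restriction $H^j(W)\to H^j(Y)$ is onto for $j\le n-2$ and zero for $j=n-1$.*

*Proof.* Consider the connecting map from positive $S^1$-equivariant symplectic homology to $H^*(W)\otimes H_*(BS^1)$. Project to $H^*(W)$ and restrict to $Y$. By [Z2, Theorem B], the image of this composite is the same for all Liouville fillings with $c_1=0$.

For $V$ the image contains $\pi^*H^{<n}(N)$. If $N$ is not spin, this follows from Remark 1.2. If $N$ is spin, it follows from the equivariant Viterbo isomorphism and Goodwillie's theorem [Go], by which $\widetilde H_*(N)$ maps to zero in $H^{S^1}_*(LN)$; see [Vi, ACF]. This proves the first claim.

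The group $H^n(Y)$ is spanned by the pullback of the top class of $N$. This is a product of classes of lower degree, so it extends over $W$. Classes which extend pair to zero on $[Y]$. Poincaré duality on $Y$ now gives the second claim. □

Let $I\subset H^*(W)$ be the ideal spanned by the classes of degree at least $n-1$ and the classes vanishing on $Y$. Then $H^*(W)/I\cong H^{<n}(N)$. We write $a\mapsto\bar a$ for the quotient map. Let $Z=W\cup_YV$.

**Lemma 3.2.** *There is a linear map $\mu\colon H^n(W)\to\mathbb Q$ such that $\mu(ab)=\langle\bar a\bar b,[N]\rangle$ whenever $a$ and $b$ have positive degrees with sum $n$.*

*Proof.* Take a plateau Hamiltonian with $c$ small, which vanishes on a collar of $Y$ and has large slope at infinity. Let $D(W)$ be its Floer homology modulo the plateau. In the limit of large slopes there is an exact triangle
$$H^*(W,Y)\to SH(W)\to D(W)\xrightarrow{\ e\ }H^{*+1}(W,Y).$$
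The constant orbits on the collar give a map $H^*(Y)\to D(W)$, whose composite with $e$ is the coboundary $\delta_W$ of the pair; see [CO].

By Lemma 3.1 there is a class $\alpha\in H^k(Z)$ which is nonzero on $N$. After scaling, it is dual to a submanifold $F$. We deform the complexes to first order, as in the bulk deformations of [Us]. That is, we tensor with $\mathbb Q[t]/t^2$, where $|t|=k-2$, and add $t$ times the count of cylinders with a free marked point on $F$. On constant orbits this only extends scalars. Cohomology classes act by cap product, and the maps above are linear for this action.

Let $\tau\in H^n(V,Y)$ be the Thom class. Its image in $SH(V)$ is a multiple of the point class. The point class is zero if $N$ is not spin. Otherwise it is a cap product with the transgression of $\alpha$, because $\alpha$ is nonzero on $\pi_k(N)$. So $t\tau$ dies in the deformed group, and $t\tau=e(\theta)$ for some $\theta\in D_{k-1}(V)$.

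Let $a\in H^j(W)$ with $0<j\le n/2$, and extend it over $V$ by $\bar a$. Choose $y_a\in H^{n-1+j}(Y)$ with $\delta_Vy_a=\bar a\tau$, taking $y_a=0$ if $\bar a=0$. Up to a sign depending only on the degrees, we have
$$a\cap\theta=t\,y_a\quad\text{in }D(V).\tag{1}$$
This is clear if $j<k$, since then $\bar a=0$. If $j\geq k$, the difference lies in $\ker e$, so it comes from loop space homology in the negative degree $k-1-j$. Fix a slope at which (1) holds for a basis of such classes $a$.

The differential and the cap product on $D$ count cylinders with at most two constraints. One is a free point on $F$. The other is a fixed point on a cycle dual to $a$. Now stretch the neck. If the free point falls into a puncture, we lose $k-2$ conditions. If the fixed point does, we lose $j-2$ conditions, because the position of that puncture is then fixed. By Lemma 2.1, punctured limits have dimension at most
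$$(k-2)+\max(j-2,0)-(n-3)<0.$$
So $D(W)$ and $D(V)$ agree at chain level, together with their cap products, and (1) holds in $D(W)$.

Let $\tau_W\in H^n(W,Y)$ be the coefficient of $t$ in $e(\theta)$, now computed in $W$. Applying $e$ to (1) gives $a\tau_W=\delta_Wy_a$. Define $\mu(z)=\langle z\tau_W,[W]\rangle$. For $b$ of degree $n-j$, Stokes' theorem expresses $\mu(ab)$ in terms of $b|_Y$ and $y_a$. It therefore equals the corresponding number for $V$, which is $\langle \bar a\bar b,[N]\rangle$. □

**Corollary 3.3.** *The Main Theorem holds if $\dim I\le1$. This is the case if $N$ is not spin or if $k=2$.*

*Proof.* By Lemma 3.2 there is a nonzero product in $H^n(W)\subset I$. If $\dim I\leq 1$, then $I=H^n(W)$ is spanned by this product. The maps $a\mapsto\bar a$ and $\mu$ then combine to the required ring isomorphism.

If $N$ is not spin, then $W$ has the Betti numbers of $N$ by Remark 1.2 and [Z1, Corollary B]. If $N$ is spin and $k=2$, the same follows from [Z1, Theorem D]. The hypothesis of that theorem, that $H^2(W)\to H^2(Y)$ is nonzero, holds by Lemma 3.1. □

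**From now on $N$ is spin and $k\ge3$.** In particular $n\ge6$.

## 4 The Coefficient System $E$

In this section we construct the local system and give a criterion for freeness.

By the rational Hurewicz theorem and the Whitney trick, there is an embedded sphere $S^k\subset N$ on which $\alpha$ is nonzero. We choose a field $\mathbb F$, an integer $h$ and a map $LZ\to\mathcal B$ as follows.

- If $k$ is even, let $\mathbb F=\mathbb Q$, $h=2$ and $\mathcal B=K(\mathbb Q,k-1)$. The map is the transgression of $\alpha$.
- If $k$ is odd, a multiple of $\alpha$ is induced by a map $Z\to S^k$. Choose a prime $p>n+2$ which does not divide the degree of this map on our sphere. We take $p$ so large that Lemma 3.1 holds over $\mathbb F_p$, and so that $\dim I$ and the Betti numbers of $N$ are unchanged. Let $\mathbb F=\mathbb F_p$, $h=p$ and $\mathcal B=\Omega S^k_{(p)}$. Since $S^k_{(p)}$ is an H-space, its free loop space is $S^k_{(p)}\times\mathcal B$, and we project to $\mathcal B$.

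In both cases the map is null-homotopic on the constant loops. From now on coefficients are in $\mathbb F$.

Let $\partial$ generate $H^{k-1}(\mathcal B)$, and put
$$\Lambda=\mathbb F[\partial]/\partial^h.$$
The algebra $C^*(\mathcal B)$ is formal; for $\Omega S^k$ this follows from the James construction. Its cohomology is exterior or a divided power algebra, and so contains $\Lambda$. Since $C^*(\mathcal B)$ is the derived endomorphism algebra of the trivial local system $\mathbb F_{\mathcal B}$, we may define
$$E=\operatorname{RHom}_\Lambda(\mathbb F,\mathbb F_{\mathcal B}).$$
We pull $E$ back to $LZ$.

The periodic resolution of $\mathbb F$ over $\Lambda$ gives $E$ a decreasing filtration indexed by $s\ge0$. It also gives a self-map $y$ of degree $|y|=h(k-1)-2$, which raises $s$ by two. The graded pieces are copies of $\mathbb F$ in degrees
$$0,\quad k-2,\quad |y|,\quad |y|+k-2,\quad 2|y|,\ \dots$$
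Let $E_s$ be the quotient made of the first $s+1$ pieces. The connecting map of $E_1$ is the cap product with $\partial$. For a pair of spaces over $LZ$, or for a Floer complex, the filtration gives a spectral sequence
$$\operatorname{Ext}^s_\Lambda(\mathbb F,H_*)\ \Longrightarrow\ H_*(-;E),\tag{2}$$
starting on the second page. Only finitely many $s$ contribute in each degree.

Put $\mathbb T=y^{-1}\operatorname{Ext}_\Lambda(\mathbb F,\mathbb F)$. It is one-dimensional in the degrees congruent to $0$ or $k-2$ modulo $|y|$, and zero otherwise. For even $k$ it is the graded field $\mathbb Q[t^{\pm1}]$, where $t^2=y$.

**Lemma 4.1.** *Let $(X,X')$ be a pair over $LZ$. Suppose there is a map $S^{k-1}\times(X,X')\to(X,X')$ which is homotopic to the identity over the base point, and such that $\partial$ takes the same nonzero value on every sphere $S^{k-1}\times\{\gamma\}$. Then $H_*(X,X')$ is a free $\Lambda$-module.*

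*Proof.* The class $[S^{k-1}]$ defines an operator $x$ on $H_*(X,X')$. The pullback of $\partial$ is $\partial$ plus a nonzero multiple of the generator of $H^{k-1}(S^{k-1})$. So after scaling $x$, the graded commutator $[\partial,x]$ is $1$. If $\partial u=0$, then $\partial^{h-1}x^{h-1}u=(h-1)!\,u$. Thus $\ker\partial=\operatorname{im}\partial^{h-1}$, which is equivalent to freeness. □

## 5 Words and their Floer Groups

In this section we associate to certain sequences of subsets of $N$ a space of loops and a Floer group of $W$, and we compare the two.

Choose a Morse function $f$ on $N$ with distinct critical values and the following properties.

- A sublevel set $T$ is a tubular neighbourhood of our sphere $S^k$ and contains exactly two critical points.
- All other critical points have index at least two.

This is possible by handle cancellation, since $n\geq6$ and both $\partial T$ and $N\setminus T$ are simply connected. We take $f$ real analytic, with a real analytic Morse–Smale gradient. Let $C$ be the critical set. Let $v=-\epsilon\nabla f$ for a small $\epsilon>0$, let $\psi_t$ be its flow, and put $\psi=\psi_1$.

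Divide $[0,\tfrac12)$ into consecutive intervals numbered $1,2,\dots$, and give $[\tfrac12,1]$ the number $\infty$. We call these intervals *slots*.

**Definition 5.1.** A *word* $w=(R_1,R_2,\dots;R_\infty)$ is a family of compact subanalytic subsets of $N$, each simply connected or empty, and almost all empty. We let $X(w)$ be the space of paths $\gamma\colon[0,1]\to N$ with $\gamma(0)=\psi\gamma(1)$ such that, on each slot $a$, the path $\gamma$ is either constant or contained in $R_a$.

We regard $X(w)$ as a subspace of $LN$ through the loops $t\mapsto\psi_t\gamma(t)$. We omit trailing empty entries, and we write $w\subset w'$ for slotwise inclusion. The empty word $w_0$ has $X(w_0)=C$. We also adjoin a largest word $w_\infty$ with $X(w_\infty)=LN$.

Reparametrization gives the following rule.

**(M)** If the entry of a slot is contained in the next or the previous nonempty entry, then emptying that slot does not change the homotopy type of $X(w)$.

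All subspaces of $X(w)$ used below are finite unions of pullbacks of path fibrations of polyhedra to polyhedra. They and their intersections are ANRs, so excision applies.

### The Floer groups

For a smooth function $m\colon S^1\times N\to(0,\infty)$, consider
$$S_m(\gamma)=\int m\,|\dot\gamma-v|^2\,dt,\qquad H_m=p(v)+\frac{|p|^2}{4m}.$$
These are Legendre dual. We only use those $m$ for which $1$ is a regular value of $S_m$.

To define $H_m$ on $\widehat W$, we cut it off to zero at a very small radius and make it linear in $r$ at a very large radius. Orbits meeting the first region have action close to zero. Orbits meeting the second have large action. So the Floer homology $HF^W(m;\mathcal F)$ below action $1$ does not depend on these modifications. Here $\mathcal F$ is any differential graded local system, as in [BDHO].

For $m'\le m$, let $HF^W(m',m;\mathcal F)$ be the homology of the cone of the continuation map. It is functorial in the pair, because the space of monotone homotopies is contractible.

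For $V$ we have the Viterbo isomorphism
$$HF^V_*(m',m;\mathcal F)\cong H_*(\{S_{m'}<1\},\{S_m<1\};\mathcal F),\tag{3}$$
natural in the pair and in $\mathcal F$. It is given by the action-filtered chain isomorphism of Abbondandolo and Schwarz [AS], with coefficients as in [BDHO]. No twist appears since $N$ is spin.

Given a word $w$ and $\delta>0$, let $R_a^\delta$ be the open $\delta$-neighbourhood of $R_a$. Let $m_{w,\delta}$ be zero at the points $(t,\psi_tq)$ with $t$ interior to slot $a$ and $q\in R_a^\delta$, and let it be $1/\delta$ elsewhere. Define
$$H^W(w;\mathcal F)=\lim_{\delta\to0}\ \operatorname*{colim}_{m>m_{w,\delta}}HF^W(m;\mathcal F).$$
For $w_\infty$ we take the colimit over all $m$. Relative groups $H^W(w',w;\mathcal F)$ are defined in the same way.

**Proposition 5.2.** *Let $w\subset w'$.*

1. *The graded $\Lambda$-modules $H^W_*(w',w)$ and $H_*(X(w'),X(w))$ are isomorphic. Maps induced by inclusions of pairs have the same ranks on both sides.*
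2. *If $k$ is even, the two sides also have the same dimensions with coefficients in $E_1$ and $E_2$.*
3. *The exact sequences of pairs with coefficients in $E$, and the spectral sequence (2), hold for the groups $H^W$.*

*Proof.* First fix finitely many functions $m$, with a common small cut-off radius. Inside this radius, add to every $H_m$ the same nonincreasing function of $r$, going from a plateau of height $3$ down to $0$. The new orbits have action at most $0$, so the groups below action $1$ do not change.

Choose a regular value $-a\in(-2,-1)$. The orbits of action below $-a$ are the same for all $m$, and continuation is an equivalence on the subcomplexes they generate. So we may compute the cones in the window $(-a,1)$, where Lemma 2.1 applies.

The structure maps of the twisted complexes are given by chains which represent compactified moduli spaces. These chains are chosen by induction on dimension. By Lemma 2.1 we may choose the same chains for $W$ and $V$ up to dimension $n-4$. Chains of higher dimension act as zero on a local system concentrated in degrees $[0,n-4]$.

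After truncation, $\mathbb F$ and $E_1$ are such systems. So is $E_2$ for even $k$, since $2(k-2)\le n-4$. For these coefficients the relative groups of $W$ and $V$ are therefore isomorphic. The isomorphisms are compatible with $\partial$ and with the finitely many continuation maps under consideration.

It follows that every composite of a transition map with a power of $\partial$ has the same rank for $W$ as for $V$. By (3) and Lemma A.1, the tower in $\delta$ for $V$ is pro-isomorphic to the homology of $(X(w'),X(w))$, which is finite-dimensional in each degree. Both the dimension of the limit and the property of being pro-isomorphic to a tower of finite-dimensional spaces are determined by these ranks. A graded $\Lambda$-module of finite type is determined by the ranks of the powers of $\partial$. This proves the first two claims.

Towers which are pro-isomorphic to towers of finite-dimensional spaces are closed under extensions, and the inverse limit is exact on them. The tower for $w_0$ is constant and finite-dimensional in each degree (see the proof of Lemma 5.3). In a given degree only finitely many graded pieces of $E$ contribute. The third claim follows. □

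Put $\mathbf T(w)=y^{-1}H^W(w;E)$, and let $Y_-=\{p(v)<0\}\subset Y$. Note that $Y_-\simeq N\setminus C$.

**Lemma 5.3.** *We have $\mathbf T(w_0)=H^{n-*}(W,Y_-)\otimes\mathbb T$. The map to $\mathbf T(w_\infty)$ factors as*
$$H^{n-*}(W,Y_-)\otimes\mathbb T\to H^{n-*}(W)\otimes\mathbb T\xrightarrow{\ \phi\ }\mathbf T(w_\infty),$$
*and $\ker\phi$ is an ideal.*

*Proof.* For $w_0$ the constant functions $m$ are cofinal. Since $v$ is small, there is a constant $m_0$ with $m_0|v|^2<1$ such that, for all constants $m\ge m_0$, every orbit of $H_m$ of action at most $1$ is constant. This persists when $H_m$ and the action bound are scaled down together.

So the Floer complex reduces to a Morse complex, which computes $H^*(\widehat W,\{H_m\le-1\})$. For $m=m_0$ the sublevel set is empty. For large $m$ it is homotopy equivalent to $Y_-$. As $E$ is trivial on constant loops, this gives the formula and the factorization.

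A class in $H^j(W)$ defines a map of local systems $E\to E[j]$ by evaluation at the base point. Continuation commutes with such maps and with the action of $\mathbb T$. Hence $\ker\phi$ is an ideal. □

### The cost of an inclusion

We say that $w\subset w'$ has *cost at most $\rho$* if the map $\mathbf T(w)\to\mathbf T(w')$ satisfies
$$\dim\operatorname{coker}_i+\dim\ker_{i-1}\le\rho\dim\mathbb T_{i-1}\quad\text{for all }i.$$
Cost is subadditive under composition, and cost $0$ means isomorphism.

**Lemma 5.4.** *Let $H=H_*(X(w'),X(w))$.*

1. *If $H$ is free over $\Lambda$, the cost is $0$.*
2. *If $H$ is the sum of a free module and one copy of $\mathbb F$ in degree $1$, the cost is at most $1$.*
3. *The inclusion $w_0\subset(\emptyset;T)$ has cost at most $2$.*

*Proof.* We must bound the dimensions of $y^{-1}H^W(w',w;E)$. Since $y$ raises the filtration by two, it suffices to bound the part $s\ge2$ of (2). By Proposition 5.2, the second page is $\operatorname{Ext}_\Lambda(\mathbb F,H)$. The algebra $\Lambda$ is self-injective, so free summands contribute only to $s=0$. This proves the first two claims.

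In the third claim, $H$ is the homology of $LT\simeq LS^k$ relative to two points. Suppose $k$ is odd. Then $H_*(LT)\cong H_*(S^k)\otimes H_*(\Omega S^k)$ is free by Lemma 4.1. We have $H=\mathbb F[1]\oplus H_*(LT)/\mathbb F$, and each summand contributes one copy of $\mathbb T$ shifted up by one.

Suppose $k$ is even. The Sullivan model of $LS^k$ has generators $a,b,\bar a,\bar b$ with $db=a^2$ and $d\bar b=-2a\bar a$, and $\partial=\bar a$. Its cohomology has a basis consisting of $1$, the classes $\bar a\bar b^i$, and classes $z_i\equiv a\bar b^i \pmod{\bar a}$, for $i\geq0$.

The spectral sequence (2) is dual to that of $d+t\bar a$. Its first differential sends $1$ to $\bar a$. Since $d\bar b^{i+1}=-2(i+1)\bar az_i$, its second differential sends $z_i$ to a nonzero multiple of $\bar a\bar b^{i+1}$. So the third page vanishes, and $t^2$ kills $H_*(LT;E)$.

The $E$-homology of the pair is therefore the sum of a module killed by $t^2$ and two copies of $\mathbb Q[t]$. These are generated in degrees congruent to $1$ modulo $k-2$. They account for the whole third page in the range $s\ge2$. The dimensions of that page are determined by those of the homology with coefficients in $\mathbb F$, $E_1$ and $E_2$. By Proposition 5.2 they are the same for $W$. □

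## 6 Attaching a Cell

In this section we prove the following estimate.

**Proposition 6.1.** *The inclusion $w_0\subset w_\infty$ has cost at most $|C|$.*

Let $z\notin T$ be a critical point, of index $j\ge2$. Let $U$ be a sublevel set which contains a neighbourhood of $T$ and exactly the critical points below $z$. Let $D$ be the descending disc of $z$, with $D\cap U=\partial D$, and put $K=U\cup D$. Let $A$ be a flow line from a point of $\partial D$ to $\partial T$, and put
$$R=T\cup A\cup D\simeq T.$$
We choose all these sets before $\epsilon$, so we may assume that $T\subset\psi U$ and $\psi D\cap T=\emptyset$.

**Lemma 6.2.** *The inclusion $(\emptyset;U)\subset(R;U)$ has cost at most $1$.*

*Proof.* The critical points above $z$ are isolated in both spaces, and we ignore them. Then $X(\emptyset;U)=X_0\sqcup\{z\}$, where $X_0\simeq LU$. Also $X(R;U)=X_1\cup X_2$. In $X_1$ the last slot lies in $U$. In $X_2$ the last slot is constant and the first lies in $R$.

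The space $X_2$ fibres over $R\cap\psi^{-1}R$. This set consists of $T$, the disc $\psi^{-1}D$, and an arc joining them. The intersection $X_1\cap X_2$ is the part over $U$. The disc $\psi^{-1}D$ misses $U$, so the base deformation retracts to its intersection with $U$. Hence $X_1\subset X_1\cup X_2$ is a homology equivalence.

Let $\Pi$ be the space of paths in $R$ from $R\cap\psi U$ to $R\cap U$. The part of $X_1$ where the first slot lies in $R$ fibres over $\Pi$ with fibre $\Omega U$. Together with $X_0$ it covers $X_1$, and it meets $X_0$ over the constant paths.

The inclusion $R\cap\psi U\subset R$ is a homotopy equivalence. So $\Pi\simeq R\cap U\simeq T\vee S^{j-1}$, with the constant paths corresponding to $T$. We obtain
$$H_*(X_1,X_0)\cong H_{*-j+1}(\Omega U)$$
as $\Lambda$-modules. This module is free by Lemma 4.1, applied to concatenation with loops sweeping out $S^k\subset T$. It vanishes in degree $0$. Adding $z$ to the subspace $X_0$ therefore adds a summand $\mathbb F[1]$, and Lemma 5.4 applies. □

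Call a compact subanalytic set $B\subset U$ *admissible* if $B$ and $B\cap R$ are both contractible. The next lemma is the main point of the paper.

**Lemma 6.3.** *Let $B$ be admissible and let $R_1,\dots,R_{l-1}$ be arbitrary entries. Then*
$$w=(R_1,\dots,R_{l-1},R;U)\ \subset\ w'=(R_1,\dots,R_{l-1},R\cup B;U)$$
*has cost $0$.*

*Proof.* Put $M=(R\cap U)\cup B$. This set is connected, and $T\subset M\subset U$.

Let $P\subset X(w')$ consist of the paths whose slot $l$ lies in $R\cup B$. Let $P^R$, $P^M$ and $P^c$ be the subspaces of $P$ where this slot lies in $R$, lies in $M$, or is constant. Let $q(\gamma)$ be the starting point of slot $l$. A subscript restricts the position of $q$. By excision,
$$H_*(X(w'),X(w))=H_*(P,\ P^R\cup P^c_B).$$

We make two deformations.

- The inclusion $P^R\subset P_R$ is a homotopy equivalence. Apply to slot $l$ a strong deformation retraction of $R\cup B$ onto $R$ which moves $B$ inside itself. The starting point stays fixed. The track of the end point is constant or lies in $B\subset U$, so we may prepend its reverse to the last slot.
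- The inclusions $P^c_B\subset P^M_B$ and $P^c_{B\cap R}\subset P^M_{B\cap R}$ are homotopy equivalences. Since $M\subset U$, a path in $M$ can be slid into the last slot while $q$ stays fixed.

Thus $P^R\cup P^c_B\subset P_R\cup P^M_B$ is an equivalence on both pieces and on their intersection. Using excision again, we get
$$H_*(X(w'),X(w))\cong H_*(P,\ P_R\cup P^M_B)\cong H_*(P_B,\ P_{B\cap R}\cup P^M_B).$$

Since $B$ is contractible and $M$ is connected, there are paths $c_q$ in $M$ from $q\in B$ to a base point of $T$, depending continuously on $q$. Let $\ell_\sigma$, for $\sigma\in S^{k-1}$, be based loops in $T$ which sweep out $S^k$. Insert $c_q\ell_\sigma c_q^{-1}$ at the start of slot $l$. This does not change $q$, and it preserves $P^M$. So it defines a map of the last pair as in Lemma 4.1. The relative homology is therefore free, and Lemma 5.4 applies. □

**Lemma 6.4.** *The inclusion $(\emptyset;U)\subset(\emptyset;K)$ has cost at most $1$.*

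*Proof.* Let $w=(\dots,R;U)$ be a word whose last nonempty finite slot is $R$, and let $B$ be admissible. By rule (M) and Lemma 6.3, each of the inclusions
$$w\subset(\dots,R,R,R;U)\subset(\dots,R,R,R\cup B;U)\subset(\dots,R,R\cup B,R\cup B;U)$$
has cost $0$. By Lemma 6.3, so does the inclusion of $(\dots,R,R\cup B,R;U)$ in the last word. Hence appending the two entries $R\cup B,R$ to $w$ has cost $0$.

Every $q\in U$ has an admissible neighbourhood in $U$. If $q\in R$, take a small conical neighbourhood. Otherwise take a small ball and join it to $R$ by an arc. So there are finitely many admissible sets $B_i$ such that the interiors in $K$ of the sets $R\cup B_i$ cover $K$.

Starting from $w_1=(R;U)$, append these sets in cyclic order as above. We obtain $w_1\subset w_2\subset\cdots$, with all inclusions of cost $0$. Let $\bar w_l$ be obtained from $w_l$ by replacing every nonempty entry by $K$. By (M), each inclusion $(\emptyset;K)\subset\bar w_l$ has cost $0$. We claim that
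$$\operatorname*{colim}_l H_*(X(\bar w_l),X(w_l))=0.\tag{4}$$

Take a compact family of paths $\gamma\in X(\bar w_l)$. Apart from the isolated critical points, they lie in $K$, because $\psi K\subset K$. Let $[t_0,\tfrac12]$ be the time not used by $w_l$.

For $u\in[0,1]$, hold $\gamma$ still on $[(1-u)t_0,t_0]$ and on $[\tfrac12,\tfrac{1+u}2]$. We run through the part of $\gamma$ between the times $(1-u)t_0$ and $\tfrac{1+u}2$ in the new slots instead, as follows. Choose functions $\varphi_i\colon K\to[0,1]$ supported in the interiors of the $R\cup B_i$, with $\max_i\varphi_i=1$. In a slot with entry $R\cup B_i$, advance the parameter of $\gamma$ from $\sigma$ to
$$\min\big(\sigma+\kappa\,\varphi_i(\gamma(\sigma)),\ \tfrac{1+u}2\big).$$
In the other new slots, stand still.

For small $\kappa>0$, equicontinuity shows that each nonconstant piece lies in the entry of its slot. It also shows that each full cycle of slots advances the parameter by a definite amount until the end is reached. So a bounded number of new slots suffices.

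We have constructed a homotopy in $X(\bar w_{l'})$, for some $l'$, which ends in $X(w_{l'})$. It keeps the members of $X(w_l)$ inside $X(w_{l'})$. This proves (4).

By Proposition 5.2, the colimit of $H^W(\bar w_l,w_l)$ vanishes as well. The same then holds with coefficients in $E$. Therefore
$$\mathbf T(R;U)\cong\operatorname{colim}\mathbf T(w_l)\cong\operatorname{colim}\mathbf T(\bar w_l)\cong\mathbf T(\emptyset;K),$$
compatibly with the maps from $\mathbf T(\emptyset;U)$. Now apply Lemma 6.2. □

*Proof of Proposition 6.1.* By Lemma 5.4, the inclusion $w_0\subset(\emptyset;T)$ has cost at most $2$. Enlarging $T$ or $K$ to the next sublevel set $U$ is a homotopy equivalence on the spaces $X(w)$, so it has cost $0$. By Lemma 6.4, each of the other $|C|-2$ critical points costs at most $1$. We end at $(\emptyset;N)$, and $X(\emptyset;N)\subset LN$ is a homotopy equivalence. □

## 7 Proof of the Main Theorem

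We keep the assumptions that $N$ is spin and $k\geq3$.

**Proposition 7.1.** *We have $\dim I\le1$.*

*Proof.* By Lemma 3.1, the map $H^*(W)\to H^*(Y_-)=H^*(N\setminus C)$ has kernel $I$. Its cokernel is $H^{n-1}(N\setminus C)\cong\mathbb F^{|C|-1}$. So $H^*(W,Y_-)\to H^*(W)$ has image $I$, and its kernel has dimension $|C|-1$ and lies in Floer degree $0$.

This kernel uses up all but one unit of the cost in Proposition 6.1. Let $\phi_I$ be the restriction to $I\otimes\mathbb T$ of the map $\phi$ of Lemma 5.3. Then
$$\dim(\operatorname{coker}\phi_I)_i+\dim(\ker\phi_I)_{i-1}\le\dim\mathbb T_{i-1}\quad\text{for all }i.\tag{5}$$

We claim that $\phi(1)$ lies in the image of $\phi_I$.

Suppose $k$ is odd. The unit has Floer degree $n$. Since $k-2<n-1<|y|$, we have $\mathbb T_{n-1}=0$, and the claim follows from (5).

Suppose $k$ is even and $\phi_I$ is not onto. Then (5) shows that $\phi_I$ is injective and that its cokernel has rank one over the graded field $\mathbb T$. So the algebra
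$$(H^*(W)\otimes\mathbb T)\big/(\ker\phi+I\otimes\mathbb T)$$
has rank at most one, and every nilpotent element vanishes in it.

Choose $a,a'\in H^*(W)$ of degrees $k$ and $n-k$ with $\langle\bar a\bar a',[N]\rangle=1$. There are $b,b'\in I\otimes\mathbb T$ such that $a+b$ and $a'+b'$ lie in $\ker\phi$. Their product lies in $\ker\phi$ and in $I\otimes\mathbb T$, so it is zero. Now extend $\mu$ by zero on the other degrees, and $\mathbb T$-linearly. Lemma 3.2 gives
$$\mu\big((a+b)(a'+b')\big)=\mu(aa')=1.$$
This is a contradiction, and the claim is proved.

Thus $1-b\in\ker\phi$ for some $b\in I\otimes\mathbb T$. The element $b$ is nilpotent and $\ker\phi$ is an ideal, so $\phi=0$. Now (5) gives $\dim(I\otimes\mathbb T)_i\le\dim\mathbb T_i$ for all $i$. Summing over a period gives $\dim I\le1$. By our choice of $p$, the same holds over $\mathbb Q$. □

*Proof of Main Theorem.* If $N$ is not spin or $k=2$, apply Corollary 3.3 directly. In all other cases Proposition 7.1 supplies its hypothesis. □

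## Appendix A Approximating $X(w)$ by Sublevel Sets

In this appendix we prove the lemma used in Proposition 5.2. Let $X^\delta(w)$ be the union of the sets $\{S_m<1\}$ over all $m>m_{w,\delta}$. By dominated convergence it equals $\{S_{m_{w,\delta}}<1\}$.

**Lemma A.1.** *The tower $H_*(X^\delta(w))$ is pro-isomorphic to $H_*(X(w))$, naturally in $w$, and this group is finite-dimensional in each degree. The same holds for pairs and with coefficients in any $E_s$.*

*Proof.* We use the coordinates of Definition 5.1, in which $|\dot\gamma-v|$ becomes comparable to $|\dot\gamma|$. Merge consecutive empty slots, so that there are only finitely many slots.

Let $O^\delta$ be the open set of $H^1$-paths which on each slot either lie in $R^\delta_a$ or are *short*, meaning that their energy is less than $\delta$. A path in $X^\delta(w)$ has energy $O(\delta)$ outside the sets $R^\delta_a$. So on each slot it either has energy $O(\delta)$ or stays within $O(\sqrt\delta)$ of $R_a$. Conversely $O^{\delta'}\subset X^\delta(w)$ for small $\delta'$. Hence the two towers are interleaved.

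The set $O^\delta$ is a finite union of open pieces, obtained by choosing one of the two alternatives for each slot. In an intersection of pieces, each slot is required to be near $R_a$, or short, or both. Up to pro-homotopy equivalence we may use continuous paths here, and let short mean of small diameter.

The corresponding subspace of $X(w)$ is a fibration over the set $Q$ of possible tuples of end points of slots. Its fibre is a product of path spaces of those $R_a$ whose slots are not required to be short. The set $Q$ is compact and subanalytic, since $\psi$ is analytic. The $R_a$ are simply connected, so this subspace has finite-dimensional homology in each degree.

Both $Q$ and the $R_a$ are neighbourhood retracts. Given $\delta'$ and a sufficiently small $\delta$, we can therefore move the end points into $Q$, make the short paths constant, and retract the other paths into the $R_a$. This homotopy takes place in the $\delta'$-space and preserves the subspace of $X(w)$. So the inclusion is a pro-homotopy equivalence on every intersection of pieces. The Mayer–Vietoris sequence and the five lemma complete the proof. □
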